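\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\m}{\mathsf m}
\newcommand{\En}{\mathcal E}
\newcommand{\tL}{\tilde L}
\newcommand{\trho}{\tilde\rho}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Orthogonal polynomials on infinitely many intervals]
{Orthogonal polynomials on infinitely many intervals:
absolutely continuous spectrum with arbitrary dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

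\begin{abstract}
Let $J$ be a Jacobi matrix with coefficients $a(T^nx)$, $b(T^nx)$, where $T$ is
ergodic, and let $p_n$ be its orthogonal polynomials. If the spectrum is purely
absolutely continuous and consists of finitely many intervals, then a rotation
of a torus governs the coefficients, the number of zeros of $p_n$ in each
interval and the zeros in the gaps. We show that for countably many intervals
the rotation can be replaced by any dynamics of finite entropy. Every aperiodic
ergodic system of finite entropy, for instance coin tossing, is isomorphic to an
ergodic family of Jacobi matrices with purely absolutely continuous spectrum,
and every infinite strictly ergodic subshift is conjugate to the hull of such a
family. Over any aperiodic ergodic system, the coefficients giving purely
absolutely continuous spectrum are dense in $L^p$, $1\le p<\infty$. The number
of zeros of $p_n$ in separated parts of the spectrum, or the degrees at which a
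zero appears in a gap, can be prescribed exactly by a strictly ergodic sequence.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an ergodic automorphism of a Lebesgue probability space $(X,\m)$
without atoms. Let $a$ and $b$ be bounded real functions on $X$ with
$\inf a>0$, and put $a_n=a(T^nx)$, $b_n=b(T^nx)$. The Jacobi matrix $J(x)$ acts
on $\ell^2(\Z)$ by
\[
 (J(x)y)_n=a_{n+1}y_{n+1}+b_ny_n+a_ny_{n-1}.
\]
The monic polynomials defined by $p_{-1}=0$, $p_0=1$ and
\begin{equation}\label{rec}
 p_{n+1}(z)=(z-b_n)p_n(z)-a_n^2p_{n-1}(z)
\end{equation}
are orthogonal with respect to the spectral measure $\mu_x$ of the restriction
of $J(x)$ to $n\ge0$. The zeros of $p_n$ are the eigenvalues of the section of
$J(x)$ with indices $0,\dots,n-1$. By $\nu_x$ we denote the spectral measure of
$J(x)$ at the site $0$, and by $\nu=\int\nu_x\,d\m(x)$ the density of states.
It has no atoms, and for almost every $x$ it is the limit distribution of the
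zeros of $p_n$, see \cite[Chapter 5]{Tes}. We write $\#Z(p_n,A)$ for the number
of zeros of $p_n$ in $A$.

For a finite union $E$ of intervals $E_j$ the behaviour of orthogonal
polynomials is well understood. Widom \cite{Wid} found their asymptotics.
Peherstorfer \cite{Peh} proved for smooth weights that
\begin{equation}\label{peh}
 \#Z(p_n,E_j)=n\omega_j+O(1),
\end{equation}
where $\omega_j$ is the harmonic measure of $E_j$. He also described the bounded
term and the zeros in the gaps through the orbit $n\omega$ modulo $1$. So all
these quantities are read off from a rotation of a torus.

How much of this is due to the finite number of intervals, and how much to
absolute continuity? Almost periodicity persists on homogeneous sets, by Sodin
and Yuditskii \cite{SY} and Peherstorfer and Yuditskii \cite{PY}; see \cite{AZ}
for recent Szeg\H o theory on general subsets of $\R$. Without any assumption on
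the set, Kotani theory \cite{Kot,Sim} and Remling's theorem \cite{Rem} show that
absolutely continuous spectrum is very restrictive. The past coefficients
determine the future ones, and coefficients taking finitely many values must be
periodic. The Kotani--Last conjecture asserted that the coefficients are always
almost periodic. It was disproved by Avila \cite{Avi} and by Volberg and
Yuditskii \cite{VY}, see also \cite{DY,YZ}. These counterexamples are still
built from periodic or almost periodic motions. Those of Avila, which can be
weakly mixing, come from repeated slow deformations of periodic potentials.
Those of Volberg and Yuditskii come from a translation on the character group of
a Widom domain. To my knowledge it has remained open whether purely absolutely
continuous spectrum is compatible with mixing or with positive entropy.

We show that it is compatible with every system of finite entropy. The main
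result, Theorem \ref{main}, concerns an arbitrary strictly ergodic (that is,
minimal and uniquely ergodic) homeomorphism of the Cantor set. It says that
\emph{any continuous coefficients can be turned into continuous coefficients
with purely absolutely continuous spectrum by lowering $a$ on an arbitrarily
small open set and making an arbitrarily small uniform perturbation.} The
spectral measures live on countably many disjoint intervals, on which they have
analytic densities. It follows that the coefficients of such a matrix can form
a Bernoulli process (Theorem \ref{univ}). It also follows that \eqref{peh} and
the description of the zeros in the gaps can be replaced by any strictly ergodic
pattern (Corollary \ref{zeros}).

The paper is organized as follows. In Section 2 we write the reflectionless
Jacobi matrices of finitely many intervals as sums over all ways of distributing
$n$ zeros among the intervals. This is the classical theta function formula
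\cite[Chapter 9]{Tes} in the Gaussian form known from random matrices
\cite{BDE}, and we include a direct proof. Section 3 contains the new
construction. We prescribe which interval receives the $n$-th zero. Each interval
then imposes one equation on the zeros placed between two of its own. We solve
this equation by placing one of those zeros at a suitable, exponentially small
distance from the interval. These controlling zeros are in turn assigned to much
shorter intervals, which need controls of their own, and so on. At each stage a
fixed proportion of the unassigned zeros is assigned. In Section 4 we show that
the resulting theta series in infinitely many variables converge, and derive the
main results. Theta functions of many exponentially short intervals were used
for another purpose by Venakides \cite{Ven}. Our convergence proof rests on a
count in the spirit of Brjuno's lemma on small divisors \cite{Bru}, and the
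correction of errors uses a lemma of B\'ar\'any and Grinberg \cite{BG}.

\section{Finitely many intervals and their representation by theta series}

In this section $E=\bigcup_{j\in I}E_j$ is a finite union of disjoint compact
intervals, with midpoints $t_j$ and lengths $|E_j|>0$, and $H$ is the monic
polynomial with simple zeros at their endpoints. The potential of a real measure
$\eta$ is $U^\eta(z)=-\int\log|z-t|\,d\eta(t)$.

If $q$ is a real polynomial of degree less than $\#I$, then $q/\sqrt H$ is the
Cauchy transform of a real measure on $E$ whose potential is continuous and
constant on each $E_j$. The masses of the $E_j$ determine $q$. So there is a
unique measure $\eta_j$ of this kind with $\eta_j(E_i)=\delta_{ij}$. Put
\[
 u_j=U^{\eta_j},\qquad B_{ij}=u_j(t_i),\qquad M_j=\int t\,d\eta_j(t).
\]
The matrix $B$ is symmetric. Nonzero measures of total mass zero have positive
logarithmic energy. Therefore $N\cdot BN>0$ if $N\ne0$ and $\sum N_j=0$, and
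\begin{equation}\label{min}
 N\cdot BN=\min\Big\{\int U^\eta\,d\eta:\ \eta(E_j)=N_j\ \text{for all }j\Big\},
\end{equation}
the minimum being taken over real measures of finite energy on $E$.

\begin{notation}
By $v_j$ we denote the potential of the arcsine distribution of $E_j$, so that
$v_j=\log(4/|E_j|)$ on $E_j$. For $w\in\R\setminus E$, let $h_w$ be the
potential of the measure on $E$ which gives mass zero to each $E_j$ and makes
$h_w(z)-\log|z-w|$ constant on each $E_j$. This measure is a combination of the
$\eta_j$ minus the balayage of the unit mass at $w$. The unit vectors are
denoted by $e_j$.
\end{notation}

\begin{lemma}\label{osc}
Let $u$ be the potential of a real measure on $E$ which gives mass zero to each
$E_j$. If $u$ is continuous, then $\sup_{\C}|u|\le\sum_j\osc_{E_j}u$.
\end{lemma}

\begin{proof}
The range of $u$ on the sphere is an interval containing $u(\infty)=0$. Suppose
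it is longer than the sum. Then it has an interior point $s\neq0$ which lies in
no $u(E_j)$ and is a regular value, and we may assume $s>0$. The set $\{u>s\}$
is bounded, has a smooth boundary disjoint from $E$, and contains each $E_j$
entirely or not at all. By Gauss' theorem the flux of $u$ through its boundary
vanishes. This is impossible, since the normal derivative has a strict sign.
\end{proof}

Suppose that $w$ and all $t_j$ belong to a set $\Gamma\subset\R$ with
\begin{equation}\label{thin}
 \sum_j\frac{|E_j|}{\dist(t_j,\Gamma\setminus\{t_j\})}\le\rho_0\le\frac1{10}.
\end{equation}
The oscillation on $E_j$ of any $v_i$, and of $\log|z-w|$, is at most twice the
$j$-th term of this sum. Hence Lemma \ref{osc} gives
\begin{equation}\label{near}
 |u_j-v_j|\le2\rho_0,\qquad |h_w|\le2\rho_0,\qquad
 \big|B_{ij}+\log|t_i-t_j|\big|\le3\rho_0\quad(i\ne j).
\end{equation}

\begin{lemma}\label{theta}
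Let $V\in\R^I$ and $\En(N)=N\cdot BN+V\cdot N$. For $n\in\Z$ let $\tau_n$ be the
sum of $e^{-\En(N)}$ over all $N\in\Z^I$ with $\sum N_j=n$, and let
$\langle\,\cdot\,\rangle_n$ be the average over these $N$ with the weights
$e^{-\En(N)}/\tau_n$. Put
\begin{equation}\label{ab}
 a_n=\frac{\sqrt{\tau_{n+1}\tau_{n-1}}}{\tau_n},\qquad
 b_n=\langle M\cdot N\rangle_{n+1}-\langle M\cdot N\rangle_n .
\end{equation}
Then the following statements hold.
\begin{enumerate}
\item[a)] For real $z>\max E$ the numbers
$P_n(z)=\langle\exp(-\sum_j N_ju_j(z))\rangle_n$ satisfy the recurrence
\eqref{rec} for all $n\in\Z$.
\item[b)] The Jacobi matrix $J$ with coefficients \eqref{ab} is bounded and its
spectrum lies in $E$. The diagonal entries of $(z-J)^{-1}$ extend continuously
from the upper half-plane to $\inte E$, with purely imaginary values.
\end{enumerate}
\end{lemma}

\begin{proof}
For $N\in\Z^I$ put $\Phi_N(z)=\exp\big(\sum_jN_j\int\log(z-t)\,d\eta_j(t)\big)$.
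This function is single valued on $\C\setminus E$ and continuous up to both sides
of $E$. If $\sum N_j=n$, then $\Phi_N(z)=z^n-(M\cdot N)z^{n-1}+\dots$ at
infinity. Let
\[
 \psi_n=\sum_{\sum N_j=n}e^{-\En(N)}\Phi_N,\qquad
 \psi_n^*=\sum_{\sum N_j=n+1}e^{-\En(N)}\Phi_N^{-1}.
\]
The Gaussian weights make the series converge uniformly on bounded sets, and near
infinity after division by the leading power of $z$.

Ad a). We take boundary values from above. On $E_j$ we have
$\overline{\Phi_N}=e^{-2(BN)_j}\Phi_N^{-1}$. Since
$\En(N+e_j)=\En(N)+2(BN)_j+B_{jj}+V_j$, it follows that
\begin{equation}\label{conj}
 \psi_n^*=e^{-B_{jj}-V_j}\,\Phi_{e_j}^{-1}\,\overline{\psi_n}\qquad\text{on }E_j .
\end{equation}
For $t\in E_j$ put $\vartheta(t)=\pi/2-\pi\eta_j((t,\infty))$, which is an
argument of $i/\Phi_{e_j}(t)$, and let
\[
 \Omega(z)=\exp\Big(\frac1\pi\int_E\frac{\vartheta(t)\,dt}{t-z}\Big).
\]
The function $\vartheta$ is H\"older continuous. It equals $-\pi/2$ at the left
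endpoints and $\pi/2$ at the right ones. So $\Omega$ has argument $\vartheta$ on
$\inte E$, has no zeros except at the endpoints, and near an endpoint its
modulus is comparable to the square root of the distance. Also $\Omega(\infty)=1$.

Let $W_{n,k}=\psi_n\psi_k^*-\psi_k\psi_n^*$. By \eqref{conj}, $W_{n,k}/\Omega$ is
real on $\inte E$, so by symmetry it continues analytically across $\inte E$.
Its singularities at the endpoints are removable, and thus it is a polynomial.
The behaviour at infinity gives
\[
 W_{n+1,n}=\tau_{n+1}^2\Omega,\qquad
 W_{n+1,n-1}=\tau_n\tau_{n+1}(z-\beta_n)\Omega
\]
with a constant $\beta_n$. For $y=\psi$ and for $y=\psi^*$ we have identically
\[
 W_{n,n-1}\,y_{n+1}-W_{n+1,n-1}\,y_n+W_{n+1,n}\,y_{n-1}=0 .
\]
Hence $P_n=\psi_n/\tau_n$ satisfies \eqref{rec} with $\beta_n$ in place of $b_n$.
Comparing the coefficients of $z^n$ gives $\beta_n=b_n$.

Ad b). By the last identity,
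\[
 y_n^-=\psi_n/\sqrt{\tau_n\tau_{n+1}}\qquad\text{and}\qquad
 y_n^+=\psi_n^*/\sqrt{\tau_n\tau_{n+1}}
\]
solve $Jy=zy$, and $a_{n+1}(y^-_{n+1}y^+_n-y_n^-y^+_{n+1})=\Omega$. Let $\omega$
be the vector of harmonic measures and $g$ the Green's function of
$\overline\C\setminus E$ with pole at infinity. All entries of $B\omega$ equal
$-\log\operatorname{cap}E$, so $\En(N)=\En(n\omega)+\En(N-n\omega)$ if
$\sum N_j=n$. Therefore $\tau_ne^{\En(n\omega)}$ stays between two positive
constants, and the exponential moments of $N-n\omega$ are bounded in $n$. It
follows that $a_n$ and $b_n$ are bounded and that
$|y_n^\pm(z)|\le C(z)e^{\mp ng(z)}$. For nonreal $z$, the $n$-th diagonal entry
of $(z-J)^{-1}$ is thus $y_n^-y_n^+/\Omega$. This function is analytic off $E$,
and by \eqref{conj} it is purely imaginary on $\inte E$.
\end{proof}

\section{Construction of the intervals}

\begin{notation}
A \emph{configuration of charge} $n$ is a set $S\subset\Z$ obtained from
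$S_n=\{k:k<n\}$ by removing finitely many elements and adding equally many
elements $k\ge n$. The removed and the added elements are its \emph{defects}. An
\emph{inversion} is a pair $k<l$ with $k\notin S$, $l\in S$. The number of
inversions is
\begin{equation}\label{inv}
 \inv S=\sum_{k\text{ defect}}\big|k-n+\tfrac12\big| .
\end{equation}
Configurations of a given charge with $i$ inversions correspond to the partitions
of $i$, so there are at most $2^i$ of them.

Let $\sigma:\N\to(0,1]$ be nonincreasing. A sequence $(\zeta_k)_{k\in\Z}$ is
\emph{$\sigma$-separated in} $\Gamma\subset\R$ if its terms lie in $\Gamma$ and,
for all $k\ne l$,
\[
\begin{aligned}
 |\zeta_k-\zeta_l|&\ge\sigma(|k-l|)&&\text{if }\zeta_k\ne\zeta_l,\\
 \dist(\zeta_k,\Gamma\setminus\{\zeta_k\})&\ge\sigma(|k-l|)&&\text{if }\zeta_k=\zeta_l .
\end{aligned}
\]
We put $A(\sigma)=1+12\sum_{s\ge0}2^{-s}\log(1/\sigma(2^s))$.
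\end{notation}

\begin{lemma}\label{count}
Let $(\zeta_k)$ be $\sigma$-separated, and let $S$ be a configuration with
$\zeta_k\ne\zeta_l$ for all its inversions $(k,l)$. Then
\[
 \sum_{(k,l)\text{ inversion}}\log\frac1{|\zeta_k-\zeta_l|}\le A(\sigma)\inv S .
\]
\end{lemma}

\begin{proof}
We may assume that the charge is $0$. Let $\mathcal K\subset\Z$ have gaps larger
than $K$, and let $\Sigma$ be the part of \eqref{inv} coming from $\mathcal K$.
We claim that $\mathcal K$ contains at most $3\Sigma/K$ inversions.

If $0\le k<l$, then $l$ is a defect and has at most $l/K$ partners $k$. If
$k<l<0$, then $k$ is a defect and has at most $(|k|-1)/K$ partners $l$. This
accounts for at most $\Sigma/K$ inversions. There remain $pq$ inversions, where
$p$ and $q$ are the numbers of nonnegative and negative defects in $\mathcal K$.
If $pq\ne0$, then
$\Sigma\ge K\big(1+\binom p2+\binom q2\big)\ge Kpq/2$. The claim follows.

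Take two partitions of $\R$ into half-open cells of length $\sigma(K)$, shifted
against each other by half a cell. If a cell contains two points of $\Gamma$,
then the indices $k$ with $\zeta_k$ in this cell have gaps larger than $K$.
Summing the claim over these cells, we see that at most $6\inv S/K$ inversions
satisfy $|\zeta_k-\zeta_l|<\sigma(K)/2$. With $\phi_s=\log(2/\sigma(2^s))$, the
sum in the lemma is therefore at most
\[
 \Big(\phi_0+6\sum_{s\ge0}2^{-s}(\phi_{s+1}-\phi_s)\Big)\inv S
 \le A(\sigma)\inv S .\qedhere
\]
\end{proof}

The next lemma and its proof are due to B\'ar\'any and Grinberg \cite{BG}.

\begin{lemma}\label{signs}
Let $\Delta_1,\dots,\Delta_n$ be vectors of norm at most $1$ in a real normed
space of dimension $d$, and let $\alpha_k\in[-1,1]$. Then there are signs
$s_k=\pm1$ such that $\|\sum_{k\le l}(s_k-\alpha_k)\Delta_k\|\le2d$ for all
$l\le n$.
\end{lemma}

\begin{proof}
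We construct vectors $\beta^l\in[-1,1]^l$ with
$\sum_{k\le l}(\beta^l_k-\alpha_k)\Delta_k=0$ and with at most $d$ entries
different from $\pm1$. Given $\beta^l$, append $\alpha_{l+1}$. If now $d+1$
entries differ from $\pm1$, move them along a linear dependence of their vectors
until one reaches $\pm1$. Finally round $\beta^n$ to signs $s_k$. An entry
$\pm1$ is never changed, so $s_k\ne\beta^l_k$ for at most $d$ indices $k\le l$.
\end{proof}

From now on $T$ is a strictly ergodic homeomorphism of the Cantor set $X$, with
invariant probability measure $\m$. Return times to nonempty clopen sets are
bounded, and ergodic averages of continuous functions converge uniformly. For
every $h$ the orbits can be cut, by a locally constant rule, into segments of
length $h$ or $h+1$, which we call \emph{columns}. Indeed, cut at the visits to
a clopen set with return times at least $h^2$, and subdivide. The same applies to
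the first return map on a nonempty clopen set.

\begin{prop}\label{constr}
Let $\zeta^0,\lambda:X\to\R$ be locally constant, and let $\rho_0>0$ be smaller
than a suitable absolute constant. Put $A=400\log(1/\rho_0)$. Suppose that
distinct values of $\zeta^0$ differ by at least $\rho_0^{12}$ and that
$\int\lambda\,d\m\ge2A+10$. Then there exist disjoint compact intervals $E_j$,
$j\in\N$, with midpoints $t_j$, continuous functions $\zeta,c:X\to\R$, and finite
sets $I_m\uparrow\N$ with the following properties.
\begin{enumerate}
\item[a)] The sets $Y_j=\zeta^{-1}(t_j)$ are nonempty and clopen, and
$\sum\m(Y_j)=1$. Moreover $|\zeta-\zeta^0|\le\rho_0$, $|c|\le\rho_0$, and
\eqref{thin} holds with $\Gamma=\zeta(X)$.
\item[b)] There is a $\sigma$ with $A(\sigma)\le A$ such that all sequences
$(\zeta(T^kx))_k$ are $\sigma$-separated in $\zeta(X)$.
\item[c)] The potentials $u_j^{(m)}$ belonging to $\bigcup_{i\in I_m}E_i$
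converge uniformly to functions $u_j$. The map which sends $x\in Y_j$ to
$u_j-v_j$ extends to a continuous map $X\to C(\overline\C)$.
\item[d)] If $y\in Y_j$ first returns to $Y_j$ after $q$ steps, then
\begin{equation}\label{bal}
 \sum_{l=0}^{q-1}\big(2u_j(\zeta(T^ly))-\lambda(T^ly)\big)=c(T^qy)-c(y).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Throughout the proof $C$ denotes absolute constants. Vectors carry the maximum
norm, and matrices the corresponding operator norm.

\smallskip
\emph{The stages.} A stage consists of numbers $\rho\le\rho_0$ and $L$, finitely
many disjoint intervals $E_j$, $j\in I$, with their potentials $u_j$, locally
constant functions $\zeta$ and $c$, and points $r_j$, $j\in I$. The points $t_j$
and $r_j$ are pairwise distinct values of $\zeta$. Put
\[
 Y_j=\zeta^{-1}(t_j),\qquad R_j=\zeta^{-1}(r_j),\qquad
 F=X\setminus\bigcup_{j\in I}Y_j .
\]
The values of $\zeta$ on $F$ are called \emph{free}, and the $r_j$ are called
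\emph{reserves}. For a value $w$ let $d(w)$ be its distance from the other values.
We require:
\begin{enumerate}
\item[(S1)] $d(w)\ge\rho^{12}$ for all values $w$, and moreover $d(t_j)\ge\rho^7$
and $d(r_j)\ge\rho/2$.
\item[(S2)] Along an orbit, a free value recurs only after at least $L/4$ steps.
\item[(S3)] The matrix of derivatives $\mathcal A=(u_i'(r_j))_{i,j\in I}$ is
invertible. The numbers $\#I$, $\|\mathcal A^{-1}\|$ and the return times to the
sets $Y_j$ and $R_j$ are at most $\rho^{-0.1}$. Also
$\m(\bigcup R_j)\le\frac23\m(F)$.
\item[(S4)] $c=0$ on $F$, and the two sides of \eqref{bal} differ by at most
$\rho^4$.
\end{enumerate}
Stage $0$ has $I=\emptyset$, $\zeta=\zeta^0$, $c=0$, $\rho=\rho_0$ and $L=4$.
From a stage we shall construct the next one, marked by a tilde, so that:
\begin{enumerate}
\item[(T1)] $\tL\ge2L$ and $\trho=\exp(-\sqrt\rho\,\tL)\le\rho^{13}$. The old
$E_j$ and $Y_j$ are kept. There are at most $\tL$ new intervals, each of length at
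most $e^{-\tL}$, and $\m(\tilde F)\le\frac{11}{12}\m(F)$.
\item[(T2)] $|\tilde c-c|\le\rho^{3/2}$ and
$|\tilde\zeta(x)-\zeta(x)|\le\min\{\rho^2,\,2\rho\,d(\zeta(x))\}$.
\item[(T3)] If $x\in F$, $\zeta(T^kx)=\zeta(x)$ and $0<|k|<\tL/4$, then
$|\tilde\zeta(T^kx)-\tilde\zeta(x)|\ge2\rho^{14}k^{-2}$.
\end{enumerate}

We first note two consequences. The data of stage $m$ carry the index $m$. By
(T2), a nonzero distance $|\zeta(x)-\zeta(x')|$ is multiplied in one step by at
least $1-4\rho_m$, and hence in all later steps together by at least $1/2$. So the
intervals created at stage $m\ge1$ contribute at most
$2L_me^{-L_m}\rho_m^{-7}\le\rho_m$ to the sum in \eqref{thin}. Thus \eqref{thin}
and \eqref{near} hold at every stage, $\Gamma$ being the set of values.

Next put
\[
 \sigma(k)=\rho_m^{14}k^{-2}\qquad\text{for }L_m/4\le k<L_{m+1}/4,
\]
where for the last stage constructed so far the range of $k$ extends to infinity.
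At that last stage all sequences $(\zeta(T^kx))_k$ are $\sigma$-separated. Indeed,
for a lag in the last range this is (S1). For a lag in an earlier range $m$, use
(S1) at stage $m$ if the two values at that stage are different or equal to some
$t_j$, and use (T3) otherwise. Furthermore
\[
 \sum_{s\ge0}2^{-s}\log\frac1{\sigma(2^s)}
 \le4\log2+\sum_m\frac{112}{L_m}\log\frac1{\rho_m}
 \le30\log\frac1{\rho_0},
\]
because $L_m^{-1}\log(1/\rho_m)=\sqrt{\rho_{m-1}}$ for $m\ge1$. Hence
$A(\sigma)\le A$.

Now let a stage be given. We take $\tL$ large and define $\trho$ by (T1). The
symbols $o$ and $O$ refer to $\tL\to\infty$. They may depend on the given stage,
but they are uniform in the point of $X$ and in the indices.

\smallskip
\emph{Step 1. Splitting the free values.} Let $w$ be a free value,
$Z=\zeta^{-1}(w)$ and $K=\lceil\tL\m(Z)/3\rceil$. Then $K$ consecutive returns to
$Z$ take $\tL/3+o(\tL)$ steps. Choose $\xi_0=0$ and
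$\xi_1,\dots,\xi_{K-1}\in[0,1]$ such that
\begin{equation}\label{xi}
 |\xi_i-\xi_{i'}|\ge\frac1{8\dist(i-i',K\Z)^2}\qquad(i\ne i').
\end{equation}
They can be chosen one after another, since the excluded set always has length at
most $\pi^2/12<1$. Put also $\xi_*=-1$. Cut the orbits of the first return map on
$Z$ into columns of length $3K$ or $3K+1$, with positions numbered from $0$. For
$0\le i<K$ the positions $i$, $K+i$, $2K+i$ get the colour $i$. The position $3K$,
if present, gets the colour $*$. A point of colour $i$ receives the value
$w_i=w+\rho^{13}\xi_i$, with the following modifications.

If $w$ is not a reserve, each colour $i\ne*$ gives rise to a new index $j$, with
$t_j=w_i$ and $r_j=w_i+\trho$. The points in the positions $i$, $K+i$ and $2K+i$
receive the values
\[
 t_j,\qquad r_j,\qquad t_j-\trho^{\,6},
\]
respectively. The first of these form $Y_j$. The last are called the
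\emph{controls} of $j$.

If $w=r_j$ is a reserve, the points of colour $0$ keep the value $r_j$, which
remains the reserve of $j$. The other points of $R_j$ form a set $D_j$, whose
return times are at most $2\rho^{-0.1}$.

Denote the function defined so far by $\zeta^\flat$; on the old $Y_j$ it equals
$\zeta$. Put $\zeta^*=\zeta^\flat+s\rho^3$ on $\bigcup D_j$ and
$\zeta^*=\zeta^\flat$ elsewhere, with locally constant signs $s=\pm1$ to be
chosen in Step 2. In Step 3 we obtain $\tilde\zeta$ from $\zeta^*$ by giving the
controls of each new index $j$ values $t_j-\ell$, where $\ell$ is locally
constant and
\begin{equation}\label{grid}
 \ell\in[\trho^{\,7},\trho^{\,5}]\cap\trho^{\,12}\Z .
\end{equation}

Whatever these choices are, for large $\tL$ both $\zeta^*$ and $\tilde\zeta$
satisfy (S1) and (S2) with the new parameters, (T3), and the bound on $\tilde\zeta$
in (T2). Indeed, $\trho$ is exponentially small compared with $\rho^{13}/K^2$,
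and a colour recurs only after $K$ returns to $Z$. Two visits to $Z$ at a lag
$0<|k|<\tL/4$ have different colours, and by \eqref{xi} their new values differ
by at least $\rho^{13}/(16k^2)$. Finally, a reserve moves by at most $2\rho^3$ and
any other free value by at most $2\rho^{13}$.

There are at most $\tL$ new indices. The new $Y_j$ fill at least a quarter of
$F\setminus\bigcup R_j$ and at most a third of $F$. Hence
$\frac23\m(F)\le\m(\tilde F)\le\frac{11}{12}\m(F)$. For a new index, $\tilde R_j$
has the same measure as the set of controls of $j$, and for an old index
$\m(\tilde R_j)=O(1/\tL)$. So $\m(\bigcup\tilde R_j)\le\frac23\m(\tilde F)$. The
return times in (S3) are $O(\tL)$.

\smallskip
\emph{Step 2. The equations of the old intervals.} If $I=\emptyset$, put
$\tilde c=0$ and skip this step. Otherwise let $u=(u_i)_{i\in I}$. For $x\in Y_j$
let $e(x)$ be $e_j$ times the left side minus the right side of \eqref{bal} at
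$y=x$, and let $e=0$ on $F$. Put
\[
 \Delta=u(\zeta^\flat+\rho^3)-u(\zeta^\flat-\rho^3)\quad\text{on }\bigcup D_j,
 \qquad\Delta=0\quad\text{elsewhere}.
\]
Then
\[
 2u(\zeta^*)-2u(\zeta)+e=g+s\Delta,
\]
where $g$ is locally constant and does not depend on the signs.

By \eqref{near}, (S1) and the derivative estimates for harmonic functions, we have
$\|u'\|\le C\rho^{-7}$ within distance $\rho^7/4$ of a free value. Likewise
$\|u'\|\le C\rho^{-1}$ and $\|u''\|\le C\rho^{-2}$ within distance $\rho/8$ of a
reserve. Together with (S4) this gives
\[
 \|g\|\le C\rho^4,\qquad\|\Delta\|\le C\rho^2,\qquad
 \big\|\Delta/(2\rho^3)-\mathcal Ae_j\big\|\le C\rho\quad\text{on }D_j .
\]

Cut the orbits into columns of length $h$ or $h+1$, where
$h=\lceil2\rho^{-0.1}\rceil$. In each column take the first point $x_j$ of every
$D_j$. By (S3) the matrix formed by the vectors $\Delta(x_j)$ has an inverse of
norm at most $\rho^{-3.1}$. The sum of $g$ over the column has norm at most
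$C\rho^{3.9}$. So there is a locally constant function $\alpha$, supported on the
chosen points, such that $|\alpha|\le C\rho^{0.8}\le1$ and $g+\alpha\Delta$ has
sum zero over every column. Its sum over any orbit segment then has norm at most
$C\rho^{1.9}$.

Now cut the orbits anew into columns of length at least $\trho^{\,-5}$, and choose
the signs on each of them by Lemma \ref{signs}. The partial sums of $g+s\Delta$
along these columns have norm at most $C\rho^{1.9}$. Subtract from $g+s\Delta$ its
mean over the column, and let $f(x)$ be the sum of the result over the points of
the column preceding $x$. Then
\[
 \|f\|\le C\rho^{1.9}\le\rho^{3/2},\qquad
 \|g+s\Delta-(f\circ T-f)\|\le\trho^{\,5}.
\]
Put $\tilde c=c+f_j$ on $Y_j$ for $j\in I$, and $\tilde c=0$ on $F$. For $j\in I$
and $y\in Y_j$ we obtain
\begin{equation}\label{old}
 \sum_{l=0}^{q-1}\big(2u_j(\zeta^*(T^ly))-\lambda(T^ly)\big)
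 =\tilde c(T^qy)-\tilde c(y)+O(\trho^{\,5}).
\end{equation}

\smallskip
\emph{Step 3. The new intervals and their controls.} Let $j$ be a new index, coming
from $Z=\zeta^{-1}(w)$. Put $G_j(z)=h_{t_j}(z)-\log|z-t_j|$, where $h_{t_j}$ refers
to the old intervals. A point $y\in Y_j$ has return time $q=\tL+o(\tL)$. Let
\[
 Q_j(y)=\sum_{l=0}^{q-1}\lambda(T^ly)-2h_{t_j}(t_j)
 -2\sum_{l=1}^{q-1}G_j(\zeta^*(T^ly)).
\]
By Step 1, the separation property noted above holds for $\zeta^*$. Apply Lemma
\ref{count} to the configuration $S_1\cup\{q\}$, whose inversions are the pairs
$(l,q)$ with $0<l<q$. Together with \eqref{near} this gives
\begin{equation}\label{gain}
 Q_j(y)\ge(2A+10)q-(2A+1)q-o(\tL)\ge4\tL .
\end{equation}

We claim that also
\begin{equation}\label{reg}
 \osc_{Y_j}Q_j\le C\rho\tL+o(\tL)\le\log(1/\trho).
\end{equation}
The sum of $\lambda$ is $\tL\int\lambda\,d\m+o(\tL)$. The terms
$G_j(\zeta^*(T^ly))$ with $T^ly\in Z$ are the same for all $y$, apart from at most
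one term of colour $*$, which is $O(1)$. In each of the other terms, replacing
$\zeta^*$ by $\zeta$ makes an error of at most $C\rho$. For a free value
$w'\ne w$ has moved by at most $2\rho\,d(w')$, the derivative of $G_j$ near $w'$
is at most $C/d(w')$, and the old $t_i$ have not moved. The function which equals
$G_j\circ\zeta$ off $Z$ and $0$ on $Z$ is $O(1)$ and is constant on each of the
finitely many level sets of $\zeta$. So its sum equals $\tL$ times its mean plus
$o(\tL)$, uniformly in $j$. This proves \eqref{reg}.

Fix $y_j\in Y_j$, and let $E_j$ be the interval with midpoint $t_j$ and
\[
 2\log(4/|E_j|)=Q_j(y_j).
\]
By \eqref{gain}, $|E_j|\le e^{-\tL}$. Between $y\in Y_j$ and $T^qy$ there is exactly
one control of $j$. Give it the value $t_j-\ell$, where $\ell$ is the number
\[
 \trho^{\,6}\exp\big(\tfrac12(Q_j(y_j)-Q_j(y))\big)
\]
rounded down to a multiple of $\trho^{\,12}$. By \eqref{reg}, condition
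\eqref{grid} holds and
\begin{equation}\label{new}
 2\log(4/|E_j|)-Q_j(y)+2\log(\trho^{\,6}/\ell)=O(\trho^{\,5}).
\end{equation}

\smallskip
\emph{Step 4. The new potentials.} A new point $t_j$ has distance at least
$\rho^{13}/(16\tL^2)$ from all other values of $\tilde\zeta$, except $r_j$ and the
values of its own controls. Apply Lemma \ref{osc}, for the enlarged system of
intervals, to $\tilde u_j-u_j$ if $j$ is old and to $\tilde u_j-v_j-h_{t_j}$ if $j$
is new. It shows that these differences are $O(\tL^3e^{-\tL})$ on $\C$.
Consequently, up to errors $O(e^{-\tL/2})$, we have at all values of $\tilde\zeta$
\[
 \tilde u_j=u_j\ \ (j\text{ old}),\qquad
 \tilde u_j=G_j\ \ (j\text{ new, away from }t_j),
\]
and $\tilde u_j(t_j)=\log(4/|E_j|)+h_{t_j}(t_j)$ for new $j$. The first derivatives
at the reserves agree to the same accuracy.

The sums in \eqref{bal} have $O(\tL)$ terms. Passing from $\zeta^*$ to
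$\tilde\zeta$ changes each term by $O(\tL^2\trho^{\,5})$, apart from the logarithmic
term of the control of $j$, which is accounted for in \eqref{new}. So by
\eqref{old} and \eqref{new}, the error in \eqref{bal} at the new stage is
$O(\tL^3\trho^{\,5})$ for all indices. This gives (S4).

Listing the old indices first, we have in operator norm
\[
 \tilde{\mathcal A}=
 \begin{pmatrix}\mathcal A+o(1)&O(\tL^3)\\
 O(\tL^3)&-\trho^{\,-1}\mathrm{Id}+O(\tL^3)\end{pmatrix}.
\]
The lower right block has an inverse of norm $O(\trho)$, and its Schur complement is
$\mathcal A+o(1)$. Hence $\|\tilde{\mathcal A}^{-1}\|=O(1)$. Since $\trho^{\,-0.1}$
grows exponentially in $\tL$, (S3) follows. We fix $\tL$ so large that all the above
holds and that $|\tilde u_j-u_j|\le\trho$ for the old $j$. This completes the
inductive step.

\smallskip
\emph{The limit.} The functions $\zeta_m$, $c_m$ and $u_j^{(m)}$ converge uniformly,
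and $\m(F_m)\to0$. Statements a), b) and d) follow from their counterparts at the
finite stages. It remains to prove the continuity in c).

Let $x\in Y_j$ with $j\notin I_m$, and put $w=\zeta_m(x)$. Let $h_w$ and $d(w)$ refer
to stage $m$. By (T1) and (T2), $E_j$ lies within distance $C\rho_md(w)$ of $w$. So
$v_j+h_w$ oscillates by at most $C\rho_m$ on each of the at most $\rho_m^{-0.1}$
intervals $E_i$, $i\in I_m$. On an interval with $i\notin I_m$ it oscillates by at
most twice the $i$-th term of \eqref{thin} plus $C\rho_m^{-7}|E_i|$, and these bounds
add up to at most $\rho_m$. Applying Lemma \ref{osc} at the later stages and passing
to the limit gives
\[
 \sup|u_j-v_j-h_w|\le C\rho_m^{0.9}.
\]
Thus on the dense set $\bigcup Y_j$ the map in c) is a uniform limit of locally
constant maps defined on $X$.
\end{proof}

\section{Main results}

\begin{thm}\label{main}
Let $T$ be a strictly ergodic homeomorphism of the Cantor set $X$. Let
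$a^\circ\ge0$ and $b^\circ$ be continuous real functions on $X$, let $U\subset X$ be
open and nonempty, and let $\varepsilon>0$. Then there are continuous functions $a>0$
and $b$, and disjoint compact intervals $E_1,E_2,\dots$, with the following
properties.
\begin{enumerate}
\item[a)] On $X$ we have $|b-b^\circ|<\varepsilon$ and $a<a^\circ+\varepsilon$. On
$X\setminus U$ we have $|a-a^\circ|<\varepsilon$.
\item[b)] For almost every $x$ the spectrum of $J(x)$ is the closure of
$\bigcup E_j$, and in the interior of each $E_j$ the measure $\nu_x$ is given by a
positive real analytic density.
\item[c)] $\nu(\bigcup E_j)=1$, and for almost every $x$ the spectrum of $J(x)$ is
purely absolutely continuous.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{The data.} Choose a nonempty clopen set $X_0\subset U$, and let $h$ bound its
return times. Approximate $a^\circ$ and $b^\circ$ within $\varepsilon/2$ by locally
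constant functions $a^1>0$ and $b^1$, and then put $a^1=0$ on $X_0$. The matrix with
these coefficients is a direct sum of finite Jacobi matrices of finitely many types.
Its blocks start at the times $k$ with $T^kx\in X_0$.

Consider a block occupying the sites $k,\dots,k+q-1$. Let $z_0<\dots<z_{q-1}$ be its
eigenvalues and $w_0,\dots,w_{q-1}>0$ the masses of its spectral measure at the first
site. Define locally constant functions $\zeta^0$ and $\gamma$ by
\begin{equation}\label{data}
 \zeta^0(T^{k+l}x)=z_l,\qquad e^{-\gamma(T^{k+l}x)}=w_l\prod_{i<l}(z_l-z_i)^2 .
\end{equation}
Put $\lambda=\gamma\circ T-\gamma+\Lambda\,1_{X_0}\circ T$. We take first $\rho_0$
small and then $\Lambda$ large. Since $\int\lambda\,d\m=\Lambda\m(X_0)$, Proposition
\ref{constr} applies.

Let $B_{ij}=u_j(t_i)$, and define $M_j$ by
$u_j(z)-v_j(z)=\operatorname{Re}((M_j-t_j)/z)+O(|z|^{-2})$. These are the limits of
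the quantities $B^{(m)}_{ij}$ and $M_j^{(m)}$ of the finite systems. The bounds for
$u_j$ and $B_{ij}$ in \eqref{near} remain true. They imply that $M_j-t_j$ and
$M_j^{(m)}-t_j$ are $O(\rho_0)$, uniformly in $j$, $m$ and $\Lambda$.

\smallskip
\emph{The theta series.} Let $X'$ be the set of points whose whole orbit lies in
$\bigcup Y_j$. It has full measure and is therefore dense. Fix $x\in X'$ and define
$j(k)$ by $T^kx\in Y_{j(k)}$. Number the blocks consecutively, let $\varkappa_k$ be
the number of the block containing $k$, and put
\[
 \chi_k=\gamma(T^kx)+c(T^kx)+\Lambda\varkappa_k .
\]
For a configuration $S$ let
\[
 N(S)=\sum_{k\in S,\ k\ge0}e_{j(k)}-\sum_{k\notin S,\ k<0}e_{j(k)} .
\]
Call $S$ \emph{ordered} if $j(k)\ne j(l)$ for all its inversions $(k,l)$. By
minimality every index occurs infinitely often in both directions. So $S\mapsto N(S)$
is a bijection from the ordered configurations of charge $n$ onto the finitely
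supported integer vectors with sum $n$.

There is a real sequence $V$ such that $\En(N)=N\cdot BN+V\cdot N$ satisfies
\begin{equation}\label{cost}
 \En(N(S_{k+1}))-\En(N(S_k))=\chi_k\qquad\text{for all }k\in\Z .
\end{equation}
Indeed, with $j=j(k)$ the left side is $B_{jj}+2(BN(S_k))_j+V_j$. From one visit $k$
to $Y_j$ to the next visit $k'$ it changes by $2\sum_{k\le l<k'}B_{j,j(l)}$. By
\eqref{bal} this equals $\chi_{k'}-\chi_k$. So it suffices to choose $V_j$ correctly
at one visit.

Let $S$ have charge $n$. Build up $S$ and $S_n$ from a common set $S_{n'}$ by adding
their elements in increasing order. By \eqref{cost}, adding the element $l$ of $S$
increases $\En$ by $\chi_l-2\sum_{k<l,\,k\notin S}B_{j(k)j(l)}$. Hence
\begin{equation}\label{pi}
 \pi(S):=e^{\En(N(S_n))-\En(N(S))}
 =\exp\Big(-{\sum}^{\pm}\chi_k+2\sum_{(k,l)\text{ inversion}}B_{j(k)j(l)}\Big).
\end{equation}
Here $\sum^\pm$ runs over the defects, with the sign $+$ for $k\ge n$ and $-$ for
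$k<n$.

Put $\varkappa(S)=\sum^\pm\varkappa_k=\sum_{k\text{ defect}}|\varkappa_k-\varkappa_n|$.
There are at most $2\inv S$ defects. So Lemma \ref{count} and \eqref{near} give, for
ordered $S$,
\[
 \pi(S)\le\exp\big(C_1\inv S-\Lambda\varkappa(S)\big),
\]
where $C_1$ depends on $\rho_0$ and $\gamma$ but not on $\Lambda$. The defects in the
block of $n$ contribute at most $h^2$ to \eqref{inv}, and any other defect $k$ at most
$2h|\varkappa_k-\varkappa_n|$. Thus $\inv S\le3h^2\varkappa(S)$ whenever
$\varkappa(S)\ge1$. From here on, sums over $S$ run over the ordered configurations of
charge $n$. We obtain
\begin{equation}\label{tail}
 \sum_{\varkappa(S)\ge1}\pi(S)\,e^{\inv S}
 \le\sum_{i\ge1}2^i\exp\Big(\Big(C_1+1-\frac{\Lambda}{3h^2}\Big)i\Big).
\end{equation}
The right side is finite for large $\Lambda$ and tends to $0$ as $\Lambda\to\infty$.
There are at most $2^h$ configurations with $\varkappa(S)=0$.

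We can now define
\[
 \theta_n=\sum_S\pi(S)\ge1,\qquad
 \overline M_n=\frac1{\theta_n}\sum_S\pi(S)\,{\sum}^\pm M_{j(k)},
\]
and
\begin{equation}\label{def}
 a_n^2=e^{\chi_{n-1}-\chi_n}\,\frac{\theta_{n+1}\theta_{n-1}}{\theta_n^2},\qquad
 b_n=M_{j(n)}+\overline M_{n+1}-\overline M_n .
\end{equation}
By \eqref{pi}, $a_n$ and $b_n$ depend on $T^nx$ only. This defines $a$ and $b$ on $X'$.

They extend continuously to $X$. Indeed, by Proposition \ref{constr}\,b), for a fixed
$S$ the set of $x$ such that $\zeta(T^kx)\ne\zeta(T^lx)$ for all inversions is clopen.
The length $|E_{j(0)}|$, extended by $0$, is a continuous function of $x$. So by
Proposition \ref{constr}\,c) each term of the two series extends continuously, and the
bounds leading to \eqref{tail} give uniform convergence. Moreover $\inf a>0$.

\smallskip
Ad a). For a block as in \eqref{data} and $0\le r\le q$, Heine's formula
\cite[Section 2.2]{Sze} gives the Hankel determinant of order $r$ as
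\[
 \mathcal D_r=\sum_{\substack{K\subset\{0,\dots,q-1\}\\ \#K=r}}\
 \prod_{l\in K}w_l\prod_{\substack{i<l\\ i,l\in K}}(z_l-z_i)^2 .
\]
It also gives the $r$-th monic orthogonal polynomial as the average of
$\prod_{l\in K}(z-z_l)$ with these weights. So the squared off-diagonal entries of the
block are $\mathcal D_{r+1}\mathcal D_{r-1}/\mathcal D_r^2$, and its diagonal entries
are the successive differences of the averages of $\sum_{l\in K}z_l$. By \eqref{data}
the term belonging to $K$ equals
\[
 \prod_{l\in K}e^{-\gamma(T^{k+l}x)}
 \prod_{\substack{i<l\\ i\notin K,\ l\in K}}(z_l-z_i)^{-2}.
\]

Compare this with \eqref{pi}. The configurations with $\varkappa(S)=0$ correspond to
the subsets $K$ of the block of $n$, and for small $\rho_0$ they are all ordered.
Suppose we keep only these terms, and replace $c$ by $0$, $M_{j(k)}$ by
$\zeta^0(T^kx)$, and $B_{j(k)j(l)}$ by $-\log|\zeta^0(T^kx)-\zeta^0(T^lx)|$. Then
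\eqref{def} gives exactly the entries of the blocks, and $a_n^2=O(e^{-\Lambda})$ when
$T^nx\in X_0$. The replacements change the quantities concerned by $O(\rho_0)$,
uniformly in $\Lambda$, and the omitted terms are controlled by \eqref{tail}. Hence
$|a-a^1|<\varepsilon/2$ and $|b-b^1|<\varepsilon/2$ if $\rho_0$ is small and then
$\Lambda$ is large.

\smallskip
Ad b). Fix $x\in X'$. Let $J^{(m)}$ be the matrix of Lemma \ref{theta} for the
intervals $E_j$ and the numbers $V_j$ with $j\in I_m$. By \eqref{min},
$N\cdot B^{(m)}N$ decreases to $N\cdot BN$ for each finitely supported $N$. So by
monotone convergence
\[
 \tau_n^{(m)}\to e^{-\En(N(S_n))}\theta_n .
\]
By \eqref{tail} and dominated convergence the averages in \eqref{ab} converge as well.
Thus the entries of $J^{(m)}$ tend to \eqref{def}. The spectra of the $J^{(m)}$ lie in
the compact set $E=\overline{\bigcup E_j}$. Hence $J^{(m)}\to J(x)$ strongly, and the
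spectrum of $J(x)$ lies in $E$.

The diagonal entry of $i(z-J^{(m)})^{-1}$ at the site $0$ has positive real part in
the upper half-plane and is real on $\inte E_j$, $j\in I_m$. By reflection it
continues to $(\C\setminus\R)\cup\inte E_j$ with positive real part. By Montel's
theorem the limit $i\int(z-t)^{-1}d\nu_x(t)$ has such a continuation too. So on
$\inte E_j$ the measure $\nu_x$ is absolutely continuous, with a positive analytic
density.

\smallskip
Ad c). Let $z$ be real and so large that $|u_i^{(m)}(z)-u^{(m)}_j(z)|\le1$ for all
$m$ and all $i,j\in I_m$. By \eqref{tail} the numbers of Lemma \ref{theta}\,a) converge
as $m\to\infty$ to a solution $P_n(z)$, $n\in\Z$, of \eqref{rec}, and
\[
 P_n(z)\exp\Big(\sum_jN_j(S_n)u_j(z)\Big)
\]
stays between two positive constants independent of $n$ and $z$. In particular
$P_{-1}(z)/P_0(z)=O(1/z)$. The quotients $P_{n+1}/P_n$ and $p_{n+1}/p_n$ are generated
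by the same maps $y\mapsto z-b_n-a_n^2/y$. For large $z$ these maps are uniform
contractions of $[z/2,\infty)$, and both quotients lie in this half-line for $n\ge0$.
So $P_n(z)/p_n(z)$ is bounded above and below, and
\[
 \log p_n(z)=-\sum_{k=0}^{n-1}u_{j(k)}(z)+O(1).
\]
Divide by $n$ and apply the ergodic theorem. This gives
\begin{equation}\label{dos}
 U^\nu(z)=\sum_j\m(Y_j)\,u_j(z)
\end{equation}
for all large real $z$.

By \eqref{near} the series converges locally uniformly in the connected set
$\C\setminus E$. Both sides of \eqref{dos} are harmonic there and symmetric about
$\R$, so \eqref{dos} holds throughout $\C\setminus E$. By \eqref{thin} some circle
separates $E_j$ from the rest of $E$. The flux of $u_i$ through it is
$-2\pi\delta_{ij}$, as it is for every $u_i^{(m)}$. Therefore $\nu(E_j)=\m(Y_j)$, and
these numbers add up to $1$.

Since $\nu$ has no atoms, $\nu_x(\bigcup\inte E_j)=1$ for almost every $x$. By b),
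$\nu_x$ is then absolutely continuous. For almost every $x$ this holds for all the
measures $\nu_{T^nx}$, $n\in\Z$. They are the spectral measures of $J(x)$ for the
standard basis, and the theorem is proved.
\end{proof}

\begin{thm}\label{univ}
In the following statements, ``admissible'' means that $a$ and $b$ are bounded,
$\inf a>0$, and $J(x)$ has purely absolutely continuous spectrum for almost every $x$.
\begin{enumerate}
\item[a)] On every infinite strictly ergodic subshift $X$ over a finite alphabet there
are admissible continuous functions $a,b$ such that $x\mapsto J(x)$ is a topological
conjugacy onto its image with the shift.
\item[b)] For every ergodic automorphism of finite entropy of a Lebesgue probability
space without atoms there are admissible functions $a,b$ such that $x\mapsto J(x)$ is a
measure-theoretic isomorphism onto its image. In particular $(a_n,b_n)$ can be
isomorphic to a Bernoulli shift of any finite positive entropy.
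\item[c)] For every ergodic automorphism of a Lebesgue probability space without atoms
and every $1\le p<\infty$, each pair of bounded measurable functions $a^\circ\ge0$,
$b^\circ$ is an $L^p$ limit of admissible pairs.
\end{enumerate}
\end{thm}

\begin{proof}
Ad a). The space $X$ is a Cantor set. Let the letters be $1,\dots,l$, and apply Theorem
\ref{main} with $b^\circ(x)=x_0$ and $\varepsilon<1/2$. Then $x_n$ is the integer
nearest to $b_n$. So the continuous map $x\mapsto(a_n,b_n)_{n\in\Z}$ is injective.

Ad b) and c). By the theorem of Jewett and Krieger \cite{Jew,Kri}, every such
automorphism is isomorphic to a strictly ergodic homeomorphism of the Cantor set. If
the entropy is finite, the model can be taken to be a subshift over a finite alphabet
\cite{Kri}, see also \cite{DGS}. So b) follows from a). For c), approximate $a^\circ$
and $b^\circ$ in $L^p$ by continuous functions on the model, and apply Theorem
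\ref{main} with $\varepsilon$ and $\m(U)$ small.
\end{proof}

Part c) applies, for example, to the Anderson model, where $a^\circ=1$ and the
$b_n^\circ$ are bounded, independent and identically distributed. Its pure point
spectrum can be made purely absolutely continuous by a stationary change of the
coefficients which is a function of the potential alone and is arbitrarily small in
the mean.

We return to the two questions about zeros studied in \cite{Peh}.

\begin{cor}\label{zeros}
Let $X$ be an infinite strictly ergodic subshift. In each of the following cases there
are continuous functions $a>0$ and $b$ satisfying b) and c) of Theorem \ref{main} and
having the stated property.
\begin{enumerate}
\item[a)] The letters are $1,\dots,l$. The spectrum lies in the union of the intervals
$K_i=[i-\frac13,i+\frac13]$, and for all $x$, $n$ and $i$
\[
 \#Z(p_n,K_i)=\#\{0\le k<n:\ x_k=i\}.
\]
\item[b)] The letters are $0$ and $1$, and the word $11$ does not occur. The interval
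$(-\frac12,\frac12)$ lies in a gap of the spectrum. If $x_0=0$, then for all $n\ge1$
\[
 \#Z\big(p_n,(-\tfrac12,\tfrac12)\big)=x_n .
\]
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $\varepsilon=1/10$ and with a set $U$ on which
$a^\circ=0$. Then $J(x)$ and its sections differ from those with the coefficients
$a^\circ,b^\circ$ by at most $3/10$ in norm. The ordered eigenvalues of the sections
therefore differ by at most $3/10$.

For a) take $a^\circ=0$ and $b^\circ(x)=x_0$. For b) take $a^\circ(x)=x_0$ and
$b^\circ(x)=1-x_0-x_1$. The unperturbed matrix is then a direct sum of blocks $(1)$ and
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. If $x_0=0$, its $n$-th
section consists of such blocks, followed by a block $(0)$ exactly when $x_n=1$.
\end{proof}

Thus the degrees at which a zero appears in a given gap can form a sequence of positive
entropy. If $X$ in a) is the coding of a sufficiently Liouville rotation by two half
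circles, then $|\#Z(p_n,K_1)-n\nu(K_1)|$ exceeds any prescribed sequence $o(n)$
infinitely often, in contrast to \eqref{peh}. Nevertheless, by the theorem of Avila,
Last and Simon \cite{ALS}, for almost every $x$ the zeros are asymptotically equally
spaced near almost every point of every $E_j$.

\begin{remark}
There is no conflict with the determinism in \cite{Kot,Sim,Rem}. The exact values of the
past coefficients determine the future ones, while their values rounded to a fixed
precision may have positive entropy.

Let us also state the limits of the results. The coefficient $a$ varies, so nothing is
claimed for discrete Schr\"odinger operators. Theorem \ref{univ}\,b) is proved for finite
entropy only. Pure absolute continuity refers to the two-sided matrix. The measure of
orthogonality $\mu_x$ may have mass outside the intervals, as already happens for
finitely many intervals.
\end{remark}

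\end{document}
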